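# Absolutely continuous spectrum for periodic operators on hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-range self-adjoint operator that is periodic under a cocompact Fuchsian group has no singular continuous spectrum, also in the presence of an arbitrary periodic magnetic field. Outside a finite set of energies, its spectral measures have locally bounded densities, with at most integrable power singularities at that set. It follows that every periodic Jacobi operator on a regular hyperbolic tiling has purely absolutely continuous spectrum. This includes the adjacency operator and the Harper operator at every flux. It also follows that all Novikov–Shubin invariants over surface groups are positive.

## 1. Introduction

### 1.1 Periodic operators

Let a group $G$ act on a countable set $V$ with finitely many orbits and finite stabilizers, and let $\mathbb T$ be the unit circle. We call a bounded self-adjoint operator $H$ on $\ell^2(V)$ **$G$-periodic** if each $H\delta_x$ is finitely supported and $H$ commutes with unitaries $T_g$, $g\in G$, such that
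$$T_g\delta_x\in\mathbb T\,\delta_{gx},\qquad T_gT_{g'}\in\mathbb T\,T_{gg'}.$$
We write $\mu_x$ for the spectral measure of $H$ at $\delta_x$.

With trivial phases, this covers Jacobi operators pulled back to regular covers of finite graphs, and all self-adjoint matrices over $\mathbb CG$.

The phases allow magnetic fields. Suppose $G$ acts isometrically on the hyperbolic plane $\mathbb H^2\supset V$, and $\omega$ is a real 1-form such that $d\omega$ is $G$-invariant. Multiply the entries $H(x,y)$ of a $G$-invariant operator by $\exp(i\int_x^y\omega)$, integrating along geodesics. The result is $G$-periodic, with $T_g\delta_x=e^{-i\chi_g(x)}\delta_{gx}$, where $d\chi_g=g^*\omega-\omega$.

### 1.2 What was known

Without magnetic fields, the spectral type is well understood for two classes of groups.

For virtually abelian groups, Floquet theory shows that there are finitely many eigenvalues and no singular continuous spectrum. For virtually free groups the same holds because the Green functions are algebraic [Ao, SS, ABS]. Banks, Garza-Vargas and Mukherjee [BGM] characterized the eigenvalues on universal covering trees. Using [ABS], they deduced that a typical periodic Jacobi operator on a tree has purely absolutely continuous spectrum.

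The next case is the universal cover of a closed surface, that is, the hyperbolic lattices, which have also been realized experimentally [KFH]. Neither method is available there. The best previous results are the following.

* **Eigenvalues.** Linnell's theorem [Li] gives the strong Atiyah conjecture for surface groups, so matrices over their group rings have finitely many eigenvalues. Klassert, Lenz, Peyerimhoff and Stollmann [KLPS] excluded finitely supported eigenfunctions on nonpositively curved tilings. Nachmias [Na] recently proved that the adjacency operator of a regular hyperbolic tiling has no $\ell^2$ eigenfunctions.
* **Regularity.** Bordenave [Bo] proved the bound $\mu_x(I)=O(1/\log(1/|I|))$ on short intervals $I$ for a class of operators that includes the standard Cayley graphs of surface groups. Nachmias notes that it extends to regular tilings. This bound allows purely singular continuous spectrum, and [Bo] points out the lack of methods for proving absolute continuity.
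* **Random potentials.** Becker and Oltman [BO] obtained absolutely continuous spectrum on certain sets of energies for the Anderson model on the $\{4,5\}$ tiling. Their proof uses the randomness.

To my knowledge, absence of singular continuous spectrum was not known for the adjacency operator of any regular hyperbolic tiling.

A related problem is the conjecture of Lott and Lück [LL, §7] that Novikov–Shubin invariants are positive. It is known for virtually abelian groups (see [Lü]) and virtually free groups [Sa]. It fails for general groups [Gr, KV].

### 1.3 Results

Let $\mathcal G$ be the class of groups with a finite-index subgroup of the form
$$F*\pi_1(S_1)*\cdots*\pi_1(S_k),\qquad k\ge0,\tag{1.1}$$
where $F$ is a finitely generated free group and the $S_\ell$ are closed orientable surfaces of genus at least two. This class contains every finitely generated discrete group of isometries of $\mathbb H^2$.

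**Theorem A.** *Let $G\in\mathcal G$ and let $H$ be $G$-periodic. There are a finite nonempty set $\Sigma\subset\mathbb R$ and constants $C<\infty$ and $0<\gamma<1$ such that every $\mu_x$ is absolutely continuous on $\mathbb R\setminus\Sigma$, with*
$$\frac{d\mu_x}{d\lambda}(\lambda)\le C\operatorname{dist}(\lambda,\Sigma)^{-\gamma}\quad\text{for almost every }\lambda.$$
*In particular, $H$ has finitely many eigenvalues and no singular continuous spectrum.*

**Theorem B.** *Let $V$ be the vertex set of the regular tiling $\{p,q\}$ of $\mathbb H^2$, where $1/p+1/q<1/2$. Let $G$ be a finite-index subgroup of its symmetry group. Let $H$ be $G$-periodic, and suppose that for $x\ne y$ the entry $H(x,y)$ is nonzero exactly when $x$ and $y$ are adjacent. Then $H$ has purely absolutely continuous spectrum.*

Theorem B covers all nonzero periodic edge weights, all periodic potentials, and constant magnetic fields of every strength. Its Euclidean analogue is false: on $\mathbb Z^2$ with irrational flux, the spectrum of the Harper operator has Lebesgue measure zero [La, AK].

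**Corollary C.** *Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two. Every non-scalar self-adjoint element of $\mathbb C\Gamma$ has purely absolutely continuous spectrum on $\ell^2(\Gamma)$. In particular, this holds for the Cayley graph of every finite generating set.*

**Corollary D.** *Let $G\in\mathcal G$, and let $M$ be any finite matrix over $\mathbb CG$. Its spectral density function $F_M(\lambda)=\operatorname{tr}_G\mathbf 1_{[0,\lambda^2]}(M^*M)$ satisfies $F_M(\lambda)-F_M(0)\le C\lambda^\alpha$ for some $C,\alpha>0$. Thus all Novikov–Shubin invariants of finite free $G$-CW complexes are positive.*

Theorem A is new when (1.1) has a surface factor. Its proof is self-contained apart from standard operator theory, Kesten's computation of the spectral radius of a free group, and the Łojasiewicz gradient inequality. To exclude eigenvalues, Theorem B also uses a combinatorial construction from [Na], and Corollary C uses [Li].

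### 1.4 The method

In Floquet theory, the density of states can be large only near critical values of the band functions. We construct one analytic function on a finite-dimensional manifold that plays the same role. Suppose an interval $I$ carries spectral mass much larger than $|I|$.

1. The operator-valued current of the states with energy in $I$ has almost no flux to infinity. It is therefore close to the curl of a Hilbert–Schmidt "stream operator" $Q$ (Section 3).
2. Each edge of a surface borders two faces, so $Q$ almost commutes with translations modulo bounded rank. Nonamenability then forces $Q$ to be close to an operator of bounded rank (Section 4).
3. That operator is an approximate Lagrange multiplier for the surface relation. We obtain an approximate critical point, with value in $I$, of a function that does not depend on $I$. The Łojasiewicz inequality finishes the proof (Section 5).

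Step 1 is a relative of the Kato–Putnam commutator estimate [Ka] and of the finite-rank commutator arguments in [Li, CS, MSY]. Step 2 uses nonamenability of representations in the sense of Bekka [Be]. The compression to finite dimensions in Step 3 is in the spirit of Choi [Ch].

## 2. Setup

Inner products are conjugate-linear in the first variable, and $|u\rangle\langle v|$ is the operator $z\mapsto\langle v,z\rangle u$. The operator norm is $\|\cdot\|$ and the Hilbert–Schmidt norm is $\|\cdot\|_2$.

A $G$-periodic operator is periodic under every finite-index subgroup. To prove Theorem A we may therefore assume that $G$ is the group (1.1), with its standard presentation
$$\Gamma=\langle s_1,\dots,s_d\mid r_1,\dots,r_k\rangle .$$
Each relator has the form $[\alpha_1,\beta_1][\alpha_2,\beta_2]\cdots$, with at least two commutators $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$ in distinct generators. Different relators involve disjoint sets of generators.

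The group $\Gamma$ is torsion-free, so it acts freely on $V$. We assume it is infinite, since otherwise $V$ is finite. If $k=0$, all sums over relators below are empty.

Put $\mathcal H=\ell^2(V)$. Choose orbit representatives $x_1,\dots,x_n$, and define the density of states
$$\nu=\frac1n\sum_{a=1}^n\mu_{x_a}.$$
Since $\mu_{gx}=\mu_x$, we have $\mu_x\le n\nu$ for every $x$. It suffices to prove Theorem A for $\nu$.

### 2.1 The polynomial of $H$

For a word $w$ in the free group on $s_1,\dots,s_d$ and a $d$-tuple of unitaries $W$, let $w(W)$ be the corresponding product. Put $U_j=T_{s_j}$. If $w$ represents $g\in\Gamma$, then $w(U)\in\mathbb T\,T_g$. In particular, $r_\ell(U)=\zeta_\ell$ is a scalar in $\mathbb T$.

Choose a word $w_g$ representing each $g$, with $w_{g^{-1}}=w_g^{-1}$. The vectors $w_g(U)\delta_{x_b}$ form an orthonormal basis of $\mathcal H$. Hence there is a finite nonempty symmetric set $S$ of these words such that
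$$H\delta_{x_a}=\sum_{w\in S}\sum_{b=1}^n h^w_{ab}\,w(U)\delta_{x_b},\qquad h^w_{ab}=\langle w(U)\delta_{x_b},H\delta_{x_a}\rangle.\tag{2.1}$$
Since $H$ is self-adjoint and commutes with $w(U)$, we have $h^{w^{-1}}_{ba}=\overline{h^w_{ab}}$. So for every tuple $W$ of unitaries on any Hilbert space $\mathcal K$, the formula
$$(h(W)\xi)_a=\sum_{w\in S}\sum_b h^w_{ab}\,w(W)\xi_b$$
defines a self-adjoint operator on $\mathcal K^n$.

Fix $L\ge1$ bounding the lengths of the relators and of the words in $S$.

### 2.2 Fox derivatives

The formula $g\cdot X=T_gXT_g^*$ defines a genuine action of $\Gamma$ on the bounded operators on $\mathcal H$, because the phases cancel. Extend it linearly to $\mathbb C\Gamma$.

For $c=\sum c(g)g\in\mathbb R\Gamma$, put $c^*=\sum c(g)g^{-1}$. If $X$ is bounded and $K$ has finite rank, then
$$\operatorname{Tr}\big((c\cdot X)K\big)=\operatorname{Tr}\big(X(c^*\cdot K)\big).\tag{2.2}$$

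The Fox derivatives $\partial_jw\in\mathbb Z\Gamma$ of a word are defined by $\partial_js_i=\delta_{ij}$ and $\partial_j(vw)=\partial_jv+v\,\partial_jw$. The element $\partial_j w$ is a signed sum of at most $|w|$ group elements. Induction on the length gives
$$\sum_j(\partial_jw)(s_j-1)=w-1\quad\text{in }\mathbb Z\Gamma.\tag{2.3}$$

For a tuple $X$ of bounded self-adjoint operators, write $U^{tX}=(e^{itX_j}U_j)_{j}$. The product rule gives
$$\frac d{dt}\Big|_{t=0}w(U^{tX})=i\Big(\sum_j(\partial_jw)\cdot X_j\Big)w(U).\tag{2.4}$$

### 2.3 A spectral gap

The action of $\Gamma$ on Hilbert–Schmidt operators is a multiple of the regular representation. Indeed, let $(x,y)$ run over orbit representatives for the free action on $V\times V$. Then the operators $g\cdot|\delta_x\rangle\langle\delta_y|$ form an orthonormal basis.

**Lemma 2.1.** *For each relator $r_\ell$ there are two generators $s_{j_1},s_{j_2}$, occurring in no other relator, and elements $c_1,c_2,t_1,t_2\in\Gamma$ with*
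$$(\partial_{j_i}r_\ell)^*=c_i(1-t_i),\qquad i=1,2.\tag{2.5}$$
*Every vector $Y$ in a multiple of the regular representation of $\Gamma$ satisfies*
$$\|Y\|^2\le2\big(\|Y-t_1Y\|^2+\|Y-t_2Y\|^2\big).\tag{2.6}$$

*Proof.* Write $r_\ell=[\alpha_1,\beta_1][\alpha_2,\beta_2]\cdots$ and $c=[\alpha_1,\beta_1]$. The Fox derivatives with respect to $\alpha_1$ and $\alpha_2$ are $1-\alpha_1\beta_1\alpha_1^{-1}$ and $c(1-\alpha_2\beta_2\alpha_2^{-1})$. So (2.5) holds with
$$c_1=1,\quad t_1=\alpha_1\beta_1^{-1}\alpha_1^{-1},\qquad c_2=c^{-1},\quad t_2=c\,\alpha_2\beta_2^{-1}\alpha_2^{-1}c^{-1}.$$

Killing all generators except $\beta_1,\beta_2$ defines a homomorphism from $\Gamma$ to the free group on $\beta_1,\beta_2$. It sends $t_i$ to $\beta_i^{-1}$, so $t_1,t_2$ freely generate a free group.

By Kesten's theorem [Ke], the element $t_1+t_1^{-1}+t_2+t_2^{-1}$ has norm $2\sqrt3$ in the regular representation of this free group, and hence in that of $\Gamma$. Therefore $\sum_i\|Y-t_iY\|^2\ge(4-2\sqrt3)\|Y\|^2\ge\frac12\|Y\|^2$. ∎

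### 2.4 A Hodge decomposition with bounded potentials

We regard functions on $\Gamma$ as formal series $\sum c(g)g$. They can be multiplied on either side by elements of the group ring. Elements of the reduced group algebra $C_r^*\Gamma$ are identified with their coefficient functions, so that $\|c\|_{\ell^\infty}\le\|c\|_{\ell^2}\le\|c\|_{C_r^*}$.

**Lemma 2.2.** *There are real-valued $\Theta_{\ell j}\in C_r^*\Gamma$ and functions $\varphi_i:\Gamma\to[0,1]$ such that, for $1\le i,j\le d$,*
$$\delta_{ij}\,1=\sum_\ell(\partial_ir_\ell)^*\,\Theta_{\ell j}+\varphi_i\,(s_j^{-1}-1).\tag{2.7}$$

*Proof.* Let $A$ be the $k\times d$ matrix $(\partial_jr_\ell)$. Lemma 2.1 gives $\|A^*Y\|^2\ge\frac12\|Y\|^2$ for $Y\in\ell^2(\Gamma)^k$. So $AA^*$ is invertible over $C_r^*\Gamma$. Put
$$\Theta=(AA^*)^{-1}A,\qquad \Pi=1-A^*\Theta.$$
These matrices have real coefficients. Right multiplication by $\Pi$ on row vectors $p\in\ell^2(\Gamma)^d$ is the orthogonal projection onto $\{p:pA^*=0\}$.

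View $p$ as a 1-cochain on the Cayley graph, with value $p_j(g)$ on the edge from $g$ to $gs_j$. The coefficient of $g$ in $(pA^*)_\ell$ is
$$\sum_j\sum_{y\in\Gamma}p_j(gy)\,(\partial_jr_\ell)(y).$$
This is the signed sum of $p$ along the loop that starts at $g$ and spells $r_\ell$. Thus $pA^*=0$ if and only if $p=d\varphi$ for some function $\varphi$ on $\Gamma$, where
$$(d\varphi)_j(g)=\varphi(gs_j)-\varphi(g).$$
In series notation, $(d\varphi)_j=\varphi\,(s_j^{-1}-1)$.

Let $e$ be the edge from $1$ to $s_i$. The $i$-th row of $\Pi$ is $\mathbf 1_e\Pi$. It is therefore the unique square-summable gradient $d\varphi_i$ closest to $\mathbf 1_e$. Normalize $\varphi_i(1)=0$. Then $\varphi_i$ is real and $\varphi_i(s_i)=\langle\mathbf 1_e,\mathbf 1_e\Pi\rangle\in[0,1]$.

Let $\varphi'=\max(0,\min(1,\varphi_i))$. Then $d\varphi'=d\varphi_i$ on $e$, and $|d\varphi'|\le|d\varphi_i|$ on every edge. So $d\varphi'$ is at least as close to $\mathbf 1_e$. By uniqueness $\varphi_i=\varphi'$, so $0\le\varphi_i\le1$.

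Equation (2.7) is now the $(i,j)$ entry of $1=A^*\Theta+\Pi$. ∎

## 3. The current and its stream operator

Put $\rho=nL|S|$.

**Proposition 3.1.** *There is a constant $B$, depending only on the presentation and on $h$, with the following property. Let $I$ be a compact interval of positive length with midpoint $\lambda$ and $\nu(I)>0$. Put*
$$\varepsilon=\frac{|I|}{\nu(I)}.$$
*There are a unit vector $\xi\in\mathcal H^n$ and self-adjoint operators $J_1,\dots,J_d,Q_1,\dots,Q_k$ on $\mathcal H$ such that:*

**(a)** *$\langle\xi,h(U)\xi\rangle\in I$ and $\|(h(U)-\lambda)\xi\|\le\varepsilon$.*

**(b)** *$\operatorname{rank}J_j\le\rho$, and for every bounded self-adjoint tuple $X$,*
$$\frac d{dt}\Big|_{t=0}\langle\xi,h(U^{tX})\xi\rangle=\sum_j\operatorname{Tr}(X_jJ_j).$$

**(c)** *$\|Q_\ell\|_2\le B$ for every $\ell$, and for every $j$,*
$$\Big\|J_j-\sum_\ell(\partial_jr_\ell)^*\cdot Q_\ell\Big\|\le\varepsilon.$$

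*Proof.* **The vector.** Let $E=\mathbf 1_I(H)$ and $m=n\nu(I)=\sum_a\|E\delta_{x_a}\|^2$. Define
$$\xi_a=m^{-1/2}E\delta_{x_a},\qquad\eta_a=(H-\lambda)\xi_a.$$
Then $\|\xi\|=1$. Applying $E$ to (2.1) gives
$$(h(U)\xi)_a=H\xi_a=\lambda\xi_a+\eta_a.\tag{3.1}$$
Each $\xi_a$ lies in the range of $E$, and $\|\eta\|\le|I|/2\le\varepsilon$. This proves (a).

**The current.** Put
$$K_w=i\sum_{a,b}h^w_{ab}\,|w(U)\xi_b\rangle\langle\xi_a|,\qquad J_j=\sum_{w\in S}(\partial_jw)^*\cdot K_w.$$
The derivative formula in (b) follows from (2.4) and (2.2). The derivative is real for every self-adjoint $X$, so $J_j$ is self-adjoint. Each $K_w$ has rank at most $n$, so $\operatorname{rank}J_j\le\rho$. This proves (b). We also have
$$\|J_j\|_2\le L\sum_{w,a,b}|h^w_{ab}|.\tag{3.2}$$

By (2.3), the symmetry of $h$, and (3.1), the divergence of the current is
$$
\begin{aligned}
\operatorname{div}J&:=\sum_j(s_j^{-1}-1)\cdot J_j=\sum_{w\in S}(w^{-1}-1)\cdot K_w\\
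&=i\sum_a\Big(|\xi_a\rangle\langle(h(U)\xi)_a|-|(h(U)\xi)_a\rangle\langle\xi_a|\Big)\\
&=i\sum_a\Big(|\xi_a\rangle\langle\eta_a|-|\eta_a\rangle\langle\xi_a|\Big).
\end{aligned}\tag{3.3}
$$

**Infinite sums of translates.** For $u\in\mathcal H$, define the Bessel norm by
$$\|u\|_{\rm Bes}^2=\sup_{\|z\|=1}\sum_{g\in\Gamma}|\langle T_gu,z\rangle|^2.$$
If $f$ is a bounded real Borel function, then
$$\sum_g|\langle T_gf(H)\delta_{x_a},z\rangle|^2=\sum_g|(f(H)z)(gx_a)|^2\le\|f\|_\infty^2\|z\|^2.$$
Consequently
$$\|\xi_a\|_{\rm Bes}\le m^{-1/2},\qquad\|\eta_a\|_{\rm Bes}\le\tfrac12|I|\,m^{-1/2}.\tag{3.4}$$

Let $\mathcal F$ be the linear span of the operators $|u\rangle\langle v|$ with $u$ and $v$ of finite Bessel norm. It is $\Gamma$-invariant and contains every $J_j$. For $c\in\ell^\infty(\Gamma)$ and $K\in\mathcal F$, define
$$c\cdot K=\sum_gc(g)\,(g\cdot K).$$
By Cauchy–Schwarz, every matrix coefficient of this series converges absolutely, and
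$$\big\|c\cdot|u\rangle\langle v|\big\|\le\|c\|_{\ell^\infty}\|u\|_{\rm Bes}\|v\|_{\rm Bes}.\tag{3.5}$$
Absolute convergence allows reindexing. For finitely supported $p$ this gives
$$(pc)\cdot K=p\cdot(c\cdot K),\qquad(cp)\cdot K=c\cdot(p\cdot K).\tag{3.6}$$

If $c\in C_r^*\Gamma$, then moreover
$$\|c\cdot K\|_2\le\|c\|_{C_r^*}\|K\|_2.\tag{3.7}$$
For finitely supported $c$, this holds because the Hilbert–Schmidt operators form a multiple of the regular representation. In general, take finitely supported $c_l\to c$ in $C_r^*\Gamma$. Then $c_l\cdot K$ is Cauchy in Hilbert–Schmidt norm, and it converges to $c\cdot K$ in operator norm by (3.5).

**The stream operator.** Define
$$Q_\ell=\sum_j\Theta_{\ell j}\cdot J_j.$$
It is self-adjoint because $\Theta_{\ell j}$ is real. By (3.2) and (3.7), $\|Q_\ell\|_2\le B$ with $B$ independent of $I$.

Apply (2.7) to $J_j$, sum over $j$, and use (3.6). For each index $i$ this gives
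$$J_i=\sum_\ell(\partial_ir_\ell)^*\cdot Q_\ell+\varphi_i\cdot\operatorname{div}J.$$
By (3.3), (3.4), (3.5) and $0\le\varphi_i\le1$, the last term has norm at most $n|I|/m=\varepsilon$. This proves (c). ∎

## 4. The stream operator has almost bounded rank

It is essential that the rank bound in the next lemma depends on neither $\varepsilon$ nor $\kappa$.

**Lemma 4.1.** *Let $t_1,t_2\in\Gamma$ satisfy (2.6), and let $0<\varepsilon\le1$. Let $Q$ be self-adjoint with $\|Q\|_2\le B$. Suppose that*
$$Q-t_i\cdot Q=F_i+R_i,\qquad\operatorname{rank}F_i\le\rho,\quad\|R_i\|\le\varepsilon\qquad(i=1,2).$$
*Then for every $\kappa\in(0,1)$ there is a self-adjoint $Q^\flat$ with*
$$\operatorname{rank}Q^\flat\le7200\rho,\qquad\|Q^\flat\|\le B,\qquad\|Q-Q^\flat\|\le C(\kappa,B)\,\varepsilon^{1-\kappa}.$$

*Proof.* Let $N(\tau)$ be the number of eigenvalues of $Q$ of modulus greater than $\tau$, counted with multiplicity. We first show that
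$$N(2\tau)\le3600\rho+800\,(\varepsilon/\tau)^2N(\tau)\qquad\text{for }\tau\ge\varepsilon.\tag{4.1}$$

Let $f(x)=\min\{1,(|x|/\tau-1)_+\}$. Thus $f=0$ on $[-\tau,\tau]$ and $f=1$ outside $(-2\tau,2\tau)$. For all real $x,y$,
$$|f(x)-f(y)|\le\sqrt{50}\,\Big|\frac\tau{x-i\tau}-\frac\tau{y-i\tau}\Big|=\frac{\sqrt{50}\;\tau|x-y|}{\sqrt{x^2+\tau^2}\sqrt{y^2+\tau^2}}.\tag{4.2}$$
To check this, we may assume $\tau=1$ and $0\le x\le y$.

* If $x\ge2$, the left side is zero.
* If $x<2$ and $y\le3$, the denominator is at most $\sqrt{50}$, and $f$ is 1-Lipschitz.
* If $x<2$ and $y>3$, the right side is at least $\sqrt{10}\,(y-2)/\sqrt{y^2+1}\ge1$.

Fix $t\in\{t_1,t_2\}$ and put $Q'=t\cdot Q$. By the resolvent identity,
$$\Delta:=\tau(Q-i\tau)^{-1}-\tau(Q'-i\tau)^{-1}=\tau(Q-i\tau)^{-1}(Q'-Q)(Q'-i\tau)^{-1}.$$
So $\Delta=F+R$ with $\operatorname{rank}F\le\rho$ and $\|R\|\le\varepsilon/\tau\le1$. Since $\|\Delta\|\le2$, we have $\|F\|\le3$ and hence $\|F\|_2^2\le9\rho$.

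Let $(e_a)$ be an orthonormal eigenbasis of $Q$, with eigenvalues $q_a$. Then $e'_a=T_te_a$ is an eigenbasis of $Q'$ with the same eigenvalues. Therefore
$$
\begin{aligned}
\langle e_a,(f(Q)-f(Q'))e'_b\rangle&=(f(q_a)-f(q_b))\,\langle e_a,e'_b\rangle,\\
\langle e_a,\Delta e'_b\rangle&=\Big(\frac\tau{q_a-i\tau}-\frac\tau{q_b-i\tau}\Big)\langle e_a,e'_b\rangle.
\end{aligned}
$$
The first expression vanishes unless $\max(|q_a|,|q_b|)>\tau$. The remaining pairs $(a,b)$ lie in $N(\tau)$ rows and $N(\tau)$ columns. Each row and each column of the matrix $\langle e_a,Re_b'\rangle$ has $\ell^2$ norm at most $\varepsilon/\tau$. So (4.2) gives
$$
\begin{aligned}
\|f(Q)-t\cdot f(Q)\|_2^2&\le50\sum_{\max(|q_a|,|q_b|)>\tau}|\langle e_a,(F+R)e'_b\rangle|^2\\
&\le100\big(9\rho+2(\varepsilon/\tau)^2N(\tau)\big).
\end{aligned}
$$
Apply (2.6) to the Hilbert–Schmidt operator $f(Q)$. Since $N(2\tau)\le\|f(Q)\|_2^2$, we obtain (4.1).

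Now put $\tau_l=40\cdot2^l\varepsilon^{1-\kappa}$ for $l\ge0$. By (4.1),
$$N(\tau_{l+1})\le3600\rho+\tfrac12\varepsilon^{2\kappa}N(\tau_l).$$
Also $N(\tau_0)\le B^2\varepsilon^{-2}$. By induction,
$$N(\tau_l)\le7200\rho+2^{-l}B^2\varepsilon^{2\kappa l-2}.$$
Choose $l=l(\kappa,B)$ with $\kappa l\ge1$ and $2^l>B^2$. The last term is then less than one, so $N(\tau_l)\le7200\rho$. Take $Q^\flat=Q\,\mathbf 1_{(\tau_l,\infty)}(|Q|)$. ∎

Suppose $\varepsilon\le1$ in Proposition 3.1. For a relator $r_\ell$, apply part (c) to the two indices $j_1,j_2$ of Lemma 2.1. By (2.5),
$$\big\|(Q_\ell-t_i\cdot Q_\ell)-c_i^{-1}\cdot J_{j_i}\big\|\le\varepsilon,\qquad i=1,2.$$
So Lemma 4.1 applies to every $Q_\ell$. Put $N_0=7200\rho$. We obtain operators
$$Q_\ell^\flat=\sum_{l=1}^{N_0}q_{\ell l}\,|y_{\ell l}\rangle\langle y_{\ell l}|,\qquad\|y_{\ell l}\|=1,\quad q_{\ell l}\in[-B,B],\tag{4.3}$$
such that, for every $j$,
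$$\Big\|J_j-\sum_\ell(\partial_jr_\ell)^*\cdot Q_\ell^\flat\Big\|\le C_\kappa\,\varepsilon^{1-\kappa}.\tag{4.4}$$
Here and below, $C_\kappa$ denotes a constant independent of $I$.

## 5. Proof of Theorem A

### 5.1 A finite-dimensional Lagrangian

Let $D$ be $n+kN_0$ times the number of reduced words of length at most $L$. Consider the real-analytic manifold
$$\mathcal M=\mathrm U(D)^d\times\{\xi\in(\mathbb C^D)^n:\|\xi\|=1\}\times(\mathbb C^D)^{kN_0}\times\mathbb R^{kN_0},$$
with the metric induced from the ambient Euclidean space. Define a real-analytic function on $\mathcal M$ by
$$\mathcal L(W,\xi,y,q)=\langle\xi,h(W)\xi\rangle-\sum_{\ell,l}q_{\ell l}\operatorname{Im}\big\langle y_{\ell l},\overline{\zeta_\ell}\,r_\ell(W)y_{\ell l}\big\rangle.$$
The matrices $W_j$ are not required to satisfy any relation.

Let $\mathcal M_0\subset\mathcal M$ be the compact set where all $\|y_{\ell l}\|\le1$ and all $|q_{\ell l}|\le B$. None of $\mathcal M$, $\mathcal M_0$ and $\mathcal L$ depends on $I$ or $\kappa$.

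**Proposition 5.1.** *Let $I$ be a compact interval with $0<|I|\le\nu(I)$, and let $\varepsilon=|I|/\nu(I)$. For every $\kappa\in(0,1)$ there is a point $z\in\mathcal M_0$ with*
$$\mathcal L(z)\in I,\qquad|\nabla\mathcal L(z)|\le C_\kappa\,\varepsilon^{1-\kappa}.$$

*Proof.* Take $\xi$ and $\lambda$ from Proposition 3.1, and take $y,q$ from (4.3). Let $Z\subset\mathcal H$ consist of the vectors $\xi_a$ and $y_{\ell l}$. Choose a subspace $\mathcal K\subset\mathcal H$ of dimension $D$ that contains $w(U)v$ for all $v\in Z$ and $|w|\le L$.

The operator $U_j$ maps $\mathcal K\cap U_j^{-1}\mathcal K$ isometrically onto $U_j\mathcal K\cap\mathcal K$. Extend this map to a unitary $W_j$ of $\mathcal K$. Then $W_j^{\pm1}u=U_j^{\pm1}u$ whenever both $u$ and $U_j^{\pm1}u$ lie in $\mathcal K$. By induction on the length,
$$w(W)v=w(U)v\qquad(v\in Z,\ |w|\le L).\tag{5.1}$$

Identify $\mathcal K$ with $\mathbb C^D$ and put $z=(W,\xi,y,q)\in\mathcal M_0$. By (5.1),
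$$h(W)\xi=h(U)\xi,\qquad\overline{\zeta_\ell}\,r_\ell(W)y_{\ell l}=y_{\ell l}.\tag{5.2}$$
Hence $\mathcal L(z)=\langle\xi,h(U)\xi\rangle\in I$. We now bound each partial derivative at $z$.

*The variables $q$.* The derivative in $q_{\ell l}$ is $-\operatorname{Im}\|y_{\ell l}\|^2=0$.

*The variables $y$.* The unitary $\overline{\zeta_\ell}\,r_\ell(W)$ fixes $y_{\ell l}$, and so does its adjoint. The derivative in a direction $u$ is therefore
$$-q_{\ell l}\operatorname{Im}\big(\langle u,y_{\ell l}\rangle+\langle y_{\ell l},u\rangle\big)=0.$$

*The variable $\xi$.* A tangent vector $u$ satisfies $\operatorname{Re}\langle u,\xi\rangle=0$. The derivative is thus $2\operatorname{Re}\langle u,(h(W)-\lambda)\xi\rangle$. By (5.2) and Proposition 3.1(a), its modulus is at most $2\varepsilon\|u\|$.

*The variables $W$.* Every tangent vector comes from a curve $W^{tX}=(e^{itX_j}W_j)_j$ with $X_j$ self-adjoint on $\mathcal K$. Extend each $X_j$ by zero to $\mathcal H$.

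Let $v,v'\in Z$ and $|w|\le L$. By the product rule, the derivative of $\langle v',w(W^{tX})v\rangle$ at $t=0$ is a sum of terms
$$\pm i\,\big\langle w'(W)^{-1}v',\,X_j\,w''(W)v\big\rangle,$$
one for each letter of $w$, where $w=w'w''$ is a splitting into a prefix and a suffix. By (5.1), each term is unchanged when $W$ is replaced by $U$.

The function $\mathcal L$ is built from such matrix coefficients, so we may compute its derivative with $U$ in place of $W$. By Proposition 3.1(b), (2.4), (4.3) and (2.2), the derivative equals
$$\sum_j\operatorname{Tr}(X_jJ_j)-\sum_{\ell,j}\operatorname{Tr}\Big(\big((\partial_jr_\ell)\cdot X_j\big)Q_\ell^\flat\Big)=\sum_j\operatorname{Tr}\Big(X_j\Big(J_j-\sum_\ell(\partial_jr_\ell)^*\cdot Q_\ell^\flat\Big)\Big).$$
The trace norm of $X_j$ is at most $\sqrt D\,\|X_j\|_2$. So (4.4) gives the required bound. ∎

### 5.2 The gradient inequality

The Łojasiewicz gradient inequality [Ło] states the following. If $f$ is real-analytic near a point $z_0$ of Euclidean space, there are $c>0$ and $\theta\in(0,1)$ such that
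$$|\nabla f(z)|\ge c\,|f(z)-f(z_0)|^\theta$$
in a neighborhood of $z_0$.

Apply it to $\mathcal L$ in analytic charts, shrinking each neighborhood so that $|\mathcal L-\mathcal L(z_0)|\le1$ there. Cover $\mathcal M_0$ by finitely many of these neighborhoods, and let $\Sigma$ be the set of values of $\mathcal L$ at their centers. Taking the smallest constant and the largest exponent, we get $c>0$ and $\theta\in(0,1)$ with
$$|\nabla\mathcal L(z)|\ge c\operatorname{dist}(\mathcal L(z),\Sigma)^\theta\qquad(z\in\mathcal M_0).\tag{5.3}$$

Since $\theta$ does not depend on $\kappa$, we can now choose $\kappa>0$ with $\gamma:=\theta/(1-\kappa)<1$.

Let $I$ be a compact interval of positive length disjoint from $\Sigma$. If $\nu(I)\ge|I|$, then Proposition 5.1 and (5.3) give
$$c\operatorname{dist}(I,\Sigma)^\theta\le C_\kappa\Big(\frac{|I|}{\nu(I)}\Big)^{1-\kappa}.$$
So in all cases
$$\nu(I)\le|I|\,\big(1+C\operatorname{dist}(I,\Sigma)^{-\gamma}\big).$$

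Thus $\nu$ is absolutely continuous on $\mathbb R\setminus\Sigma$, with density at most $1+C\operatorname{dist}(\lambda,\Sigma)^{-\gamma}$. Since $\nu$ has compact support, the term $1$ can be absorbed into the constant.

The bound passes to every $\mu_x\le n\nu$. The vectors $\delta_x$ span a dense subspace of $\mathcal H$, so the singular spectral subspace of $H$ is the range of $\mathbf 1_\Sigma(H)$. This proves Theorem A. ∎

## 6. Consequences

### Proof of Theorem B

The group $G$ has a finite-index surface subgroup of genus at least two, so Theorem A applies. It remains to exclude eigenvalues. We use the following combinatorial result of Nachmias [Na, Theorems 2.6 and 2.7, and the proof of Theorem 2.3].

> For every regular hyperbolic tiling there are a finite-index subgroup $\Lambda$ of its symmetry group, a homomorphism $\phi:\Lambda\to\mathbb Z$, and a function $f:V\to\mathbb Z$ with two properties. First, $f(gx)=f(x)+\phi(g)$ for $g\in\Lambda$. Second, every vertex $v$ has a neighbor $\hat v$ such that $v$ is the unique maximizer of $f$ among $\hat v$ and the neighbors of $\hat v$.

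The rest is the monotone labelling argument of Bordenave, Sen and Virág [BSV], which we write out to cover weights and phases.

Let $\Gamma\le G\cap\Lambda$ be torsion-free of finite index, and let $\nu$ be the density of states. By cocompactness, there is an integer $R\ge1$ such that $|f(x)-f(y)|\le R$ whenever $x$ and $y$ are at distance at most two.

Fix an integer $N>R$. For $0\le c<N$, let $f_c(x)\in\{0,\dots,N-1\}$ be the residue of $f(x)-c$ modulo $N$, and put
$$V_c=\{x:f_c(x)<R\}.$$

Suppose $H\psi=\lambda\psi$ and $\psi=0$ on $V_c$. We show that $\psi(v)=0$ for all $v$, by induction on $f_c(v)$. If $f_c(v)\ge R$, then $\hat v$ and all its neighbors other than $v$ have smaller values of $f_c$. The eigenvalue equation at $\hat v$ therefore reduces to $H(\hat v,v)\psi(v)=0$. Hence $\psi(v)=0$.

Let $\Gamma_N=\{g\in\Gamma:\phi(g)\in N\mathbb Z\}$. Let $\mathcal N$ be the von Neumann algebra of operators that commute with $T_g$ for all $g\in\Gamma_N$. For $X\in\mathcal N$, let $\operatorname{tr}X$ be the average of $\langle\delta_x,X\delta_x\rangle$ over the finitely many $\Gamma_N$-orbits. The function $|X(x,y)|^2$ is $\Gamma_N$-invariant, so $\operatorname{tr}(X^*X)=\operatorname{tr}(XX^*)$.

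The projections $P=\mathbf 1_{\{\lambda\}}(H)$ and $\mathbf 1_{V_c}$ lie in $\mathcal N$. We have shown that $\mathbf 1_{V_c}$ is injective on the range of $P$. The polar decomposition of $\mathbf 1_{V_c}P$ thus gives $Y\in\mathcal N$ with $Y^*Y=P$ and $YY^*\le\mathbf 1_{V_c}$. Hence
$$\nu(\{\lambda\})=\operatorname{tr}P\le\operatorname{tr}\mathbf 1_{V_c}.$$
Each vertex lies in exactly $R$ of the $N$ sets $V_c$. Averaging over $c$ gives $\nu(\{\lambda\})\le R/N$. Letting $N\to\infty$ shows that $H$ has no eigenvalues. ∎

### Proof of Corollary C

The kernel of a surjection $\Gamma\to\mathbb Z$ is free, so $\Gamma$ is a torsion-free extension of a free group with cyclic quotient. For such groups, Linnell [Li] proved that every nonzero element of $\mathbb C\Gamma$ acts injectively on $\ell^2(\Gamma)$. A non-scalar element therefore has no eigenvalues, and Theorem A applies. ∎

### Proof of Corollary D

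Apply Theorem A to $H=M^*M$. Integrating the density bound gives $\mu_x((0,t])\le Ct^{1-\gamma}$ for all small $t>0$. Hence $F_M(\lambda)-F_M(0)\le C\lambda^{2(1-\gamma)}$ for small $\lambda$. Since $F_M$ is bounded, this holds for all $\lambda>0$ after increasing $C$. For a finite free $G$-CW complex, take $M$ to be the cellular differentials. ∎

## 7. Sharpness and scope

1. Eigenvalues do occur in Theorem A, both on trees [BGM] and on semiregular hyperbolic tilings [Na].
2. No single exponent $\gamma<1$ works for all operators. If $g$ has infinite order, the spectral density of $(g+g^{-1})^{2l}$ is of order $\lambda^{-1+1/(2l)}$ as $\lambda\downarrow0$.
3. Genus one cannot be allowed in (1.1). The Harper operator on $\mathbb Z^2$ has no eigenvalues, by the argument of Section 6 with $f$ the first coordinate. At irrational flux its spectrum has measure zero, so it is purely singular continuous. In our proof the genus enters only through Lemma 2.1.
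4. We do not prove smoothness of the density or rationality of the Novikov–Shubin invariants. The proof also does not cover Schrödinger operators on the continuous hyperbolic plane, where the current through an arc has infinite rank.
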